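\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\dra}{\dashrightarrow}
\newcommand{\rd}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[The Iitaka fibration in unbounded dimension]{Uniformity of the Iitaka fibration\\ in unbounded dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of Kodaira dimension $d>0$. We show that the pluricanonical degree needed to define the Iitaka fibration of $X$ equals $a+b$ up to factors depending only on $d$. Here $b$ is the index of the general fiber and $a$ is the Fujita invariant of the canonical model. The dimension of $X$ plays no role. In particular, if the base is not uniruled, then every multiple $m\geq c(d)\,b$ of $b$ will do. We extend the result to log canonical pairs, and show by examples that neither $a$ nor $b$ can be omitted.
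\end{abstract}

\maketitle

\section{Introduction}

The following statement was conjectured by Hacon and McKernan \cite[Conjecture 1.7]{hm}. It was recently proved by OpenAI \cite{oai}, and a second proof is due to Hu, Liu and Shen \cite{hls}.

\begin{thm}[\cite{oai}, \cite{hls}]\label{thm:0}
For every $n$ there is a positive integer $m_n$ such that $|m_nK_X|$ defines the Iitaka fibration of every smooth complex projective $n$-fold $X$ of non-negative Kodaira dimension.
\end{thm}

This degree depends on the dimension of $X$, although the image of the map has dimension only $\kappa(X)$. In this paper we fix the Kodaira dimension, let the dimension be arbitrary, and determine the order of magnitude of the degree that is needed.

Two invariants enter the answer. Let $d=\kappa(X)>0$, and let $F$ be a very general fiber of a smooth model of the Iitaka fibration. The first invariant is the \emph{index}
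\[
b=\min\{m>0 : h^0(F,mK_F)\neq0\}.
\]
For the second, recall that by \cite{bchm} the image $Y_{\rm can}$ of $\varphi_{rK_X}$ and the $\Q$-divisor class $H=\frac1r\cO(1)$ on it do not depend on $r$, if $r$ is sufficiently divisible. For a resolution $\mu:Y\to Y_{\rm can}$, the \emph{Fujita invariant} of this canonical model is
\[
a=\min\{t\geq0 : K_Y+t\mu^*H\text{ is pseudo-effective}\}.
\]
It vanishes exactly when $Y$ is not uniruled. Otherwise it lies between $2/\delta$ and $2d/\delta$, where $\delta$ is the least $H$-degree of a rational curve through a very general point (Lemma \ref{lem:fujita}).

For varieties of general type, Theorem \ref{thm:0} is due to Hacon--McKernan, Takayama and Tsuji \cite{hm}, \cite{taka}, \cite{tsu}. The first results in intermediate Kodaira dimension depend on $b$ and on a bound $k$ for the middle Betti number of a smooth model of the canonical cover of $F$. Fujino and Mori \cite{fm} treated $d=1$, and Viehweg and Zhang \cite{vz} treated $d=2$. For arbitrary $d$, Pacienza \cite[Theorem 1.2]{pac} found a threshold $m(n,b,k)$ beyond which every non-empty system $|mK_X|$ defines the fibration. He assumed that
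\begin{enumerate}
\item[(i)] the base is not uniruled;
\item[(ii)] the variation is maximal;
\item[(iii)] $F$ has a good minimal model.
\end{enumerate}
Di Cerbo \cite{dc1} made that result effective, and Birkar and Zhang \cite{bz} obtained a degree depending on $n,b,k$ without (i)--(iii). Our main result involves neither $n$ nor $k$, and needs none of (i)--(iii).

\begin{thm}\label{thm:main}
For every $d\geq1$ there is an integer $c(d)$ with the following property. Let $X$ be a smooth complex projective variety of any dimension with $\kappa(X)=d$, and let $m$ be a positive integer.
\begin{enumerate}
\item If $|mK_X|$ defines the Iitaka fibration, then $b$ divides $m$ and $m\geq a/(d+1)$.
\item If $b$ divides $m$ and $m\geq c(d)(a+b)$, then $|mK_X|$ defines the Iitaka fibration.
\end{enumerate}
In particular, the least degree $m(X)$ defining the Iitaka fibration satisfies
\[
\frac{a+b}{d+2}\ \leq\ m(X)\ \leq\ (c(d)+1)(a+b).
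\]
\end{thm}

Thus, up to a factor depending on $d$, the only obstructions are the index of the fiber and rational curves of small degree covering the canonical model. A collection of varieties of bounded positive Kodaira dimension admits a common Iitaka degree if and only if $a$ and $b$ are bounded on it. We prove the theorem for log canonical pairs (Theorem \ref{thm:log}). The case $a=0$ reads as follows.

\begin{cor}\label{cor:main}
Let $X$ be a smooth complex projective variety with $\kappa(X)=d\geq 1$, whose Iitaka base is not uniruled. Then $|mK_X|$ defines the Iitaka fibration for every multiple $m$ of $b$ with $m\geq c(d)\,b$. It is empty when $b$ does not divide $m$.
\end{cor}

Under the hypotheses of \cite[Theorem 1.2]{pac} the given fiber space is the Iitaka fibration. So the corollary contains that theorem, with $m(n,b,k)$ replaced by $c(d)\,b$. For instance, if the fibers have trivial canonical bundle and the base is not uniruled, then one threshold serves for fibers of all dimensions.

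It is natural to ask whether the threshold in Corollary \ref{cor:main} can be made independent of $b$, and whether hypothesis (i) can be dropped from it. Both answers are negative.

\begin{thm}\label{thm:sharp}
Let $d\geq1$.
\begin{enumerate}
\item For every $b\geq2$ there is a smooth projective variety $X$ with $\kappa(X)=d$ and index $b$, satisfying {\rm(i)--(iii)}, such that $|bK_X|$ and $|2bK_X|$ are non-empty and $m(X)=3b$.
\item For every $q\geq3$ there is a smooth projective variety $X$ with $\kappa(X)=d$, $b=1$ and $m(X)=q=a/(d+1)$.
\end{enumerate}
\end{thm}

The dependence on $d$ is also necessary. Varieties of general type have $a=0$ and $b=1$, so the examples of \cite{etw} force $c(d)$ to grow at least doubly exponentially.

The proof of Theorem \ref{thm:main} starts, like those of its predecessors, from the canonical bundle formula $D=K_Y+B+M$ on the base. The Betti number in \cite{fm}, \cite{pac} and \cite{bz} is there to bound the denominators of $M$ and to control the coefficients of $B$. We do neither. We observe instead that the fractional part of $mD$ is at most $B$ whenever $b$ divides $m$. Hence $\rd{mD}=K_Y+L$, where $L$ is integral and at least as positive as $(m-1)D$. The price is that $L$ need not be nef. This is handled by the following statement, which we deduce from Birkar's theorem on polarised varieties \cite{bir}.

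\begin{thm}\label{thm:adj}
For every $d\geq1$ there is an integer $k(d)$ with the following property. Let $Y$ be a smooth projective variety of dimension $d$ and $L$ an integral divisor on $Y$. Suppose that there is a nef and big $\Q$-divisor $A$ such that $L-A$ is pseudo-effective and $2K_Y+A$ is big. Then $|m(K_Y+L)|$ is birational for all $m\geq k(d)$.
\end{thm}

When $K_Y$ is pseudo-effective, the hypothesis just says that $L$ is big. Taking $L=(\nu-1)K_Y+\nu M$, we see that \cite[Theorem 1.3]{pac} holds without the nefness of $M$, with threshold $k(d)\nu$.

Our constants are explicit in terms of Birkar's, but we do not compute them for $d\geq2$. For $d=1$ we give sharp bounds in Proposition \ref{prop:curve}. We do not use Theorem \ref{thm:0}, and we do not reprove it: by Theorem \ref{thm:main}, in positive Kodaira dimension it is equivalent to bounding $a$ and $b$ in terms of $n$.

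Pseudo-effective thresholds were used for effective birationality in \cite{vz}, \cite{dc1}, \cite[\S4]{dc2} and \cite{bz}, with a nef part of bounded Cartier index. Passing to a minimal model in order to treat a big integral divisor is the idea of \cite[Corollary 1.4]{bir}, which concerns Calabi--Yau pairs. Logarithmic versions of Theorem \ref{thm:0} are proved in \cite{oai2} and \cite{hls}. In \cite[Corollary 1.2]{hls} it suffices to bound the dimension of one stratum dominating the base. In the absence of a boundary this is again the dimension of $X$.

\section{Preliminaries}

\subsection{Notation and conventions}
All varieties are complex and projective. For a $\Q$-divisor $D$ on a normal variety $X$ we put $\{D\}=D-\rd D$ and
\[
H^0(X,D)=\{u\in\C(X)^* : \Div u+D\geq0\}\cup\{0\}=H^0(X,\rd D).
\]
A linear system is \emph{birational} if its map is birational onto the image. We write $D\succeq D'$ if $D-D'$ is pseudo-effective. A pair $(X,\Delta)$ has an effective boundary with rational coefficients. It is lc, klt or $\varepsilon$-lc if all its log discrepancies are $\geq0$, $>0$ or $\geq\varepsilon$, respectively. We say sub-lc when negative coefficients are allowed.

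\subsection{The Fujita invariant}
For a nef and big $\Q$-divisor $H$ on a smooth variety $Y$ of dimension $d$, set
\[
a(Y,H)=\min\{t\geq0 : K_Y+tH\succeq0\}.
\]
This number is unchanged by pull-back to a smooth birational model, because the relative canonical divisor is effective and exceptional. For singular $Y$ we compute it on a resolution.

\begin{lem}\label{lem:fujita}
Let $Y$ be smooth.
\begin{enumerate}
\item $a(Y,H)=0$ if and only if $Y$ is not uniruled.
\item If $H$ is integral, then $a(Y,H)\leq d+1$.
\item If $Y$ is uniruled and $\delta$ is the least $H$-degree of a rational curve through a very general point, then $2\leq\delta\cdot a(Y,H)\leq2d$.
\end{enumerate}
\end{lem}

\begin{proof}
These facts are well known. Part (1) is proved in \cite{bdpp}. By Kawamata--Viehweg vanishing, $h^0(Y,K_Y+jH)$ is a polynomial of degree $d$ in $j\geq1$ when $H$ is integral. It cannot vanish at all of $j=1,\dots,d+1$, which gives (2).

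A rational curve $C$ through a very general point is free. So $-K_Y\cdot C\geq2$, and pseudo-effective classes have non-negative degree on $C$. This gives the first inequality in (3). If $0<t<a(Y,H)$, then by \cite{bdpp} there is a covering family of curves $C$ with $(K_Y+tH)\cdot C<0$. By the Miyaoka--Mori theorem \cite[II.5.8]{kol}, each point of $C$ lies on a rational curve of $H$-degree at most $2d\,(H\cdot C)/(-K_Y\cdot C)<2d/t$. This gives the second inequality.
\end{proof}

\subsection{The Iitaka fibration of a pair}\label{ss:iitaka}
Let $(X_0,\Delta_0)$ be an lc pair with $\kappa(K_{X_0}+\Delta_0)=d\geq1$, and put
\[
R_m=H^0(X_0,m(K_{X_0}+\Delta_0)).
\]
We say that $R_m$ \emph{defines the Iitaka fibration} if the quotients of its elements generate the function field of the Iitaka base. This holds for all sufficiently divisible $m$ \cite[Theorem 2.1.33]{laz}.

If $R_r$ defines the Iitaka fibration, let $Y_r$ be the image of the associated map and let $H_r=\frac1r\cO_{Y_r}(1)$. We set
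\begin{equation}\label{eq:a}
a=\inf_r a(Y_r,H_r),
\end{equation}
the infimum being over all such $r$. On a common resolution we have $H_{jr}\succeq H_r$, so $a(Y_{jr},H_{jr})\leq a(Y_r,H_r)$. If $\bigoplus R_m$ is finitely generated, the infimum is therefore attained for sufficiently divisible $r$. Thus \eqref{eq:a} extends the definition in the introduction.

An \emph{adapted model} consists of a log resolution $\nu:X\to X_0$ and a morphism $f:X\to Y$ with connected fibers onto a smooth variety, such that $f$ represents the Iitaka fibration and every prime divisor whose image in $Y$ has codimension at least $2$ is $\nu$-exceptional. By flattening \cite[Lemma 7.3]{vie}, adapted models exist, with $Y$ dominating any prescribed model of the base.

Let $\Delta$ be the strict transform of $\Delta_0$ plus the reduced $\nu$-exceptional divisor. Then $K_X+\Delta-\nu^*(K_{X_0}+\Delta_0)$ is effective and exceptional. Hence
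\begin{equation}\label{eq:Rm}
R_m=H^0(X,m(K_X+\Delta)),
\end{equation}
and membership in this space can be tested on the prime divisors that are not $\nu$-exceptional.

Let $F$ be a very general fiber of $f$. Iitaka's theorem, applied to $K_X+\Delta$, gives $\kappa(K_F+\Delta|_F)=0$. So there is a unique effective $\Q$-divisor $G\sim_\Q K_F+\Delta|_F$. The space $H^0(F,m(K_F+\Delta|_F))$ has dimension one if $m(K_F+\Delta|_F-G)$ is principal, and is zero otherwise. The first case occurs exactly for the multiples of a positive integer $b$, the \emph{index}. By base change the same holds on the generic fiber $X_\eta$, over the field $\C(Y)$. We shall see in Lemma \ref{lem:sections} that $b$ does not depend on the model.

\subsection{Multiplier ideals and separation of points}
The next lemma is a standard use of Nadel vanishing; compare \cite[Lemma 2.3.4]{hmx}.

\begin{lem}\label{lem:sep}
Let $M$ and $N$ be integral divisors on a smooth variety $Y$ of dimension $d$. If $|M|$ is birational and $N-(d+1)M$ is big, then $|K_Y+N|$ is birational.
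\end{lem}

\begin{proof}
Pulling $N$ back to a smooth birational model does not change $H^0(Y,K_Y+N)$. After doing so and replacing $M$ by its moving part, we may assume that $|M|$ is free. Write $N-(d+1)M\sim_\Q A+E$ with $A$ ample and $E$ effective. Let $x,y\notin\Supp E$ be distinct points lying over the open set where $\varphi_M$ is an isomorphism onto its image.

Take general members $M_0,\dots,M_d$ of $|M|$ through $x$, and a member $M'$ containing $y$ but not $x$. Put
\[
\Theta=\frac d{d+1}(M_0+\dots+M_d)+M'+E.
\]
The first summand has multiplicity at least $d$ at $x$, and by Bertini's theorem it is klt away from $x$. So the subscheme defined by the multiplier ideal $\cI(\Theta)$ has $x$ as an isolated point. It also contains $y$. Since $N-\Theta$ is ample, $H^1(Y,\cO_Y(K_Y+N)\otimes\cI(\Theta))=0$ by \cite[Theorem 9.4.8]{laz}. Hence some section of $K_Y+N$ vanishes at $y$ and not at $x$.
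\end{proof}

\section{Positivity of the direct images}

Throughout this section we fix an adapted model $f:(X,\Delta)\to Y$.

\subsection{Descending the sections to the base}
The construction here is that of Fujino and Mori \cite{fm}. Let $\psi\in\C(X)$ generate $H^0(X_\eta,b(K_X+\Delta)|_{X_\eta})$, and put
\[
W=K_X+\Delta+\tfrac1b\Div\psi.
\]
The horizontal part of $W$ is effective. For prime divisors $P\subset Y$ and $Q\subset X$ with $f(Q)=P$, let $\mu_Q$ be the multiplicity of $Q$ in $f^*P$. Define
\begin{equation}\label{eq:D}
\gamma_P=\min_{f(Q)=P}\frac{\ord_QW}{\mu_Q},\qquad D=\sum_P\gamma_PP,\qquad E=W-f^*D.
\end{equation}
The sum is finite. A component of $E$ with negative coefficient has image of codimension at least $2$ in $Y$, so it is $\nu$-exceptional.

\begin{lem}\label{lem:sections}
If $b$ does not divide $m$, then $R_m=0$. If $b$ divides $m$, then $u\mapsto\psi^{m/b}f^*u$ is an isomorphism $H^0(Y,\rd{mD})\to R_m$. Consequently $D$ is big, and $b=\gcd\{m>0:R_m\neq0\}$.
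\end{lem}

\begin{proof}
Restriction to $X_\eta$ proves the first assertion. It also shows that, when $b$ divides $m$, every non-zero element of $R_m$ has the form $\psi^{m/b}f^*u$ with $u\in\C(Y)^*$. Such a function lies in $R_m$ if and only if
\[
f^*\Div u+mW=f^*(\Div u+mD)+mE\geq0.
\]
By \eqref{eq:D} this implies $\Div u+mD\geq0$. Conversely, if $\Div u+mD\geq0$, then the displayed inequality holds along every divisor that is not $\nu$-exceptional. This suffices, by the remark after \eqref{eq:Rm}.

Some $R_m$ defines the Iitaka fibration, so $D$ is big. Then $\rd{mD}$ has sections for all large $m$, which gives the formula for $b$.
\end{proof}

\subsection{The canonical bundle formula and rounding}
We use the following form of the canonical bundle formula, which goes back to Kawamata and Ambro \cite{amb}. In it, $\mathbf A^*(X,\Gamma)$ is the b-divisor whose coefficient at a divisor over $X$ is the discrepancy if this is $>-1$, and is $0$ otherwise.

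\begin{thm}[{\cite[Definition 3.2 and Theorem 3.6]{fg}}]\label{thm:cbf}
Let $f:X\to Y$ be a surjective morphism with connected fibers between smooth varieties. Let $\Gamma$ and $D$ be $\Q$-divisors with $K_X+\Gamma\sim_\Q f^*D$. Assume that $(X,\Gamma)$ is sub-lc over the generic point of $Y$ and that $f_*\cO_X(\lceil\mathbf A^*(X,\Gamma)\rceil)$ has rank one. For a prime divisor $P\subset Y$, let $t_P$ be the largest $t$ such that $(X,\Gamma+tf^*P)$ is sub-lc over the generic point of $P$. Write
\[
D=K_Y+B+M,\qquad B=\sum_P(1-t_P)P.
\]
Then $M$ is the push-forward of a nef $\Q$-divisor on a birational model over $Y$. In particular $M\succeq0$.
\end{thm}

Fix a rational number $e\geq1$ such that
\begin{equation}\label{eq:e}
\{m\Delta_0\}\leq e\Delta_0\quad\text{for all positive multiples $m$ of $b$.}
\end{equation}
One can take $e=1$ if $b\Delta_0$ is integral, in particular if $\Delta_0=0$. One can also take $e=1$ if the coefficients are standard, that is, equal to $1$ or of the form $1-1/j$. In general one can take the inverse of the smallest non-zero coefficient. Condition \eqref{eq:e} passes from $\Delta_0$ to $\Delta$.

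The next proposition takes the place of the bound on the denominators of $M$.

\begin{prop}\label{prop:key}
We have $D\succeq K_Y$, and for every positive multiple $m$ of $b$,
\[
\rd{mD}\succeq eK_Y+(m-e)D.
\]
\end{prop}

\begin{proof}
We apply Theorem \ref{thm:cbf} to $\Gamma=\Delta-E$. We have $K_X+\Gamma\sim_\Q f^*D$. Over the generic point $E$ is effective, so $(X,\Gamma)$ is sub-lc there. The b-divisor $\lceil\mathbf A^*(X,\Gamma)\rceil$ is effective, and its trace on $X_\eta$ is at most $\lceil E\rceil|_{X_\eta}$. Since $E|_{X_\eta}$ is effective of Iitaka dimension zero, the rank is one. Thus $D=K_Y+B+M$ with $M\succeq0$.

Let $P\subset Y$ be any prime divisor, and let $Q$ attain the minimum in \eqref{eq:D}. Put $\mu=\mu_Q$ and $\theta=\ord_Q\Delta$. Since $\ord_QE=0$, the coefficient of $Q$ in $\Gamma+t_Pf^*P$ is $\theta+t_P\mu$, and this is at most $1$. Therefore
\[
\ord_PB=1-t_P\geq\frac{\mu-1+\theta}{\mu}\geq0.
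\]
In particular $D\succeq K_Y$.

As $b$ divides $m$, the divisor $mW-m\Delta$ is integral. So $\mu m\gamma_P=\ord_Q(mW)$ is congruent to $m\theta$ modulo the integers. Hence, for some integer $j$ with $0\leq j\leq\mu-1$,
\[
\{m\gamma_P\}=\frac{j+\{m\theta\}}{\mu}\leq e\,\frac{\mu-1+\theta}{\mu}\leq e\ord_PB.
\]
This proves that $\{mD\}\leq eB$. It follows that
\[
\rd{mD}-eK_Y-(m-e)D=eM+(eB-\{mD\})\succeq0.\qedhere
\]
\end{proof}

\section{Birationality of big pluriadjoint systems}

The dependence of our constants on $d$ comes from the following result.

\begin{thm}[{Birkar \cite[Theorem 1.1]{bir}}]\label{thm:birkar}
For every $d\geq 1$ and $\varepsilon>0$ there is an integer $\beta(d,\varepsilon)$ with the following property. If $V$ is a projective $\varepsilon$-lc variety of dimension $d$ and $N$ is a nef and big integral Weil divisor with $N-K_V$ pseudo-effective, then $|mN|$ is birational for all $m\geq\beta(d,\varepsilon)$.
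\end{thm}

\subsection{Proof of Theorem \ref{thm:adj}}
We have no control on the singularities of a minimal model of $K_Y+L$. We therefore remove the integral part of a fixed divisor from $L$, and then take a minimal model for half of what remains. Put $\beta=\beta(d,1/4)$.

\smallskip
\emph{Step 1: a $\frac14$-lc pair.}
Replace $A$ by $(1-\eta)A$ for a small rational $\eta>0$. Then $2K_Y+A$ is still big, and $L-A$ is now big. So $L\sim_\Q A+E$ with $E$ effective. Let $\pi:Y'\to Y$ be a log resolution of $(Y,E)$, and consider the integral divisors
\[
L'=\pi^*L-\rd{\pi^*E}\sim_\Q\pi^*A+\{\pi^*E\},\qquad N'=2K_{Y'}+L'.
\]
The divisor $L'$ is big. So is $N'$, because $N'\succeq\pi^*(2K_Y+A)$. Hence $N'-K_{Y'}=\frac12(N'+L')$ is big as well.

The divisor $\Gamma_0=\frac12\{\pi^*E\}$ has simple normal crossings and coefficients less than $\frac12$, so $(Y',\Gamma_0)$ is $\frac12$-lc. As $\pi^*A$ is nef and big, it is $\Q$-linearly equivalent to an ample divisor plus an arbitrarily small multiple of a fixed effective divisor. Thus there is an effective $\Theta\sim_\Q\pi^*A$ such that $(Y',\Gamma_0+\Theta)$ is klt. Put $\Gamma=\Gamma_0+\frac12\Theta$. Each log discrepancy of $(Y',\Gamma)$ is the average of those of $(Y',\Gamma_0)$ and $(Y',\Gamma_0+\Theta)$. Therefore
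\[
(Y',\Gamma)\text{ is $\tfrac14$-lc}\qquad\text{and}\qquad N'\sim_\Q2(K_{Y'}+\Gamma).
\]

\smallskip
\emph{Step 2: the system $|\beta(2K_Y+L)|$ is birational.}
Since $K_{Y'}+\Gamma$ is big, the pair has a $\Q$-factorial minimal model $\phi:Y'\dra V$ by \cite[Theorem 1.2]{bchm}. Log discrepancies do not decrease under $\phi$. So $(V,\phi_*\Gamma)$ is $\frac14$-lc, and hence so is $V$. The integral Weil divisor $N=\phi_*N'$ is nef and big, and $N-K_V=\phi_*(N'-K_{Y'})$ is big. By Theorem \ref{thm:birkar}, $|\beta N|$ is birational.

On a common resolution, the pull-back of $N'$ minus the pull-back of $N$ is effective. Moreover $\pi_*N'=2K_Y+L-\rd E\leq2K_Y+L$. Inside $\C(Y)$ we therefore have
\[
H^0(V,\beta N)\subset H^0(Y',\beta N')\subset H^0(Y,\beta(2K_Y+L)),
\]
and the claim follows.

\smallskip
\emph{Step 3: conclusion.}
Put $s=(d+1)\beta$ and $k(d)=2s+1$. The divisors $L$ and $2K_Y+L$ are big, hence so is their average $K_Y+L$. For $m\geq k(d)$ the divisor
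\[
m(K_Y+L)-K_Y-s(2K_Y+L)=(m-2s-1)(K_Y+L)+(s+1)L
\]
is therefore big. Lemma \ref{lem:sep}, applied with $M=\beta(2K_Y+L)$, shows that $|m(K_Y+L)|$ is birational.\qed

\subsection{Proof of Theorem \ref{thm:main}}
Theorem \ref{thm:main} is the case $\Delta_0=0$, $e=1$ of the following statement. Corollary \ref{cor:main} then follows from Lemmas \ref{lem:fujita}(1) and \ref{lem:sections}.

\begin{thm}\label{thm:log}
Put $c(d)=4\big((d+1)k(d)+1\big)$. Let $(X_0,\Delta_0)$ be a projective lc pair of any dimension with $\kappa(K_{X_0}+\Delta_0)=d\geq1$. Let $a$ and $b$ be as in \S\ref{ss:iitaka}, and let $e$ satisfy \eqref{eq:e}.
\begin{enumerate}
\item If $|\rd{m(K_{X_0}+\Delta_0)}|$ defines the Iitaka fibration, then $b$ divides $m$ and $m\geq a/(d+1)$.
\item If $b$ divides $m$ and $m\geq c(d)\,e\,(a+b)$, then this system defines the Iitaka fibration.
\end{enumerate}
\end{thm}

\begin{proof}
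(1) The divisibility follows from Lemma \ref{lem:sections}. By \eqref{eq:a} and Lemma \ref{lem:fujita}(2),
\[
a\leq a(Y_m,H_m)=m\cdot a(Y_m,\cO(1))\leq(d+1)m.
\]

(2) Choose $r$ and a rational number $t$ with $a(Y_r,H_r)\leq t\leq a+1$. Take an adapted model whose base $Y$ dominates $Y_r$, and let $H$ be the pull-back of $H_r$ to $Y$. Then $H$ is nef and big, and $K_Y+tH\succeq0$. By Lemma \ref{lem:sections}, $rH$ is the moving part of $|\rd{rD}|$, so $D\succeq H$. In particular $K_Y\succeq-tD$. With $s=e+(e-1)t$, Proposition \ref{prop:key} gives
\begin{equation}\label{eq:adjoint}
\rd{mD}-K_Y\succeq(m-s)D\qquad\text{for all positive multiples $m$ of $b$.}
\end{equation}

Let $\ell$ be the least multiple of $b$ with $\ell>s+2t$. Then
\[
\ell\leq e+(e+1)t+b\leq2ea+3e+b\leq4e(a+b).
\]
Put $L=\rd{\ell D}-K_Y$ and $A=(\ell-s)H$. By \eqref{eq:adjoint} we have $L\succeq A$, and
\[
2K_Y+A=2(K_Y+tH)+(\ell-s-2t)H
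\]
is big. By Theorem \ref{thm:adj}, the system $|k\rd{\ell D}|$ is birational, where $k=k(d)$.

Now let $m\geq c(d)\,e\,(a+b)$ be a multiple of $b$. Then $m\geq(d+1)k\ell+\ell>(d+1)k\ell+s$. Using \eqref{eq:adjoint} again, we get
\[
\rd{mD}-K_Y-(d+1)k\rd{\ell D}\succeq\big(m-s-(d+1)k\ell\big)D,
\]
and the right-hand side is big. By Lemma \ref{lem:sep} the system $|\rd{mD}|$ is birational. By Lemma \ref{lem:sections}, $R_m$ defines the Iitaka fibration.
\end{proof}

\subsection{The case of Kodaira dimension one}
When the base is a curve, Proposition \ref{prop:key} gives explicit bounds. They are sharp by Remark \ref{rmk:curve}.

\begin{prop}\label{prop:curve}
Let $X$ be smooth with $\kappa(X)=1$, let $g$ be the genus of the Iitaka base, and let $m$ be a multiple of $b$. Then $|mK_X|$ defines the Iitaka fibration in each of the following cases:
\begin{enumerate}
\item $g=0$ and $m>a+1$;
\item $g=1$ and $m\geq\max(6,3b)$;
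\item $g\geq2$ and $m\geq3$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\deg D>0$, and Proposition \ref{prop:key} gives
\[
\deg D\geq2g-2,\qquad\deg\rd{mD}\geq2g-2+(m-1)\deg D.
\]
It suffices to show that $\deg\rd{mD}\geq2g+1$. For $g\geq2$ this is immediate. For $g=0$ it follows from $a=2/\deg D$. For $g=1$, write $m=m_1+m_2+m_3$, where the $m_i\geq2$ are multiples of $b$. Each $\rd{m_iD}$ has positive degree, and $\rd{mD}\geq\sum\rd{m_iD}$.
\end{proof}

\section{Examples}

\subsection{A construction}
We combine two standard devices: free actions on abelian varieties, and Calabi--Yau hypersurfaces in projective bundles.

\begin{lem}\label{lem:free}
Every finite group $G$ acts freely on some abelian variety $Z$, fixing a non-zero holomorphic form of top degree.
\end{lem}

\begin{proof}
Let $T$ be an abelian surface. For each cyclic subgroup $C\subset G$ choose an injective homomorphism $\iota:C\to T$. Let $Z_C$ be the variety of maps $z:G\to T$ such that $z(cg)=z(g)+\iota(c)$ for all $c\in C$ and $g\in G$. The group $G$ acts on it by $(\gamma z)(g)=z(g\gamma)$.

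A choice of coset representatives identifies $Z_C$ with $T^{[G:C]}$, and $G$ acts by permutations of the factors composed with translations. Since $\dim T$ is even, the top forms are invariant. A non-trivial $c\in C$ has no fixed point, because $(cz)(1)=z(1)+\iota(c)$. So $Z=\prod_CZ_C$ has the required properties.
\end{proof}

If $G$ acts on a smooth variety $V$, then $X=(V\times Z)/G$ is smooth and projective, and
\begin{equation}\label{eq:inv}
H^0(X,mK_X)=H^0(V,mK_V)^G.
\end{equation}

We obtain $V$ as follows. Let $G$ act on a smooth variety $S$, not necessarily faithfully. Let $\Lambda$ be a $G$-linearized line bundle on $S$, and let $q\geq3$. Consider the bundle of rank one quotients
\[
p:\PP(\Lambda\oplus\cO_S^{\,q-1})\to S.
\]
It has invariant fiber coordinates $x\in H^0(\cO(1)\otimes p^*\Lambda^{-1})$ and $y_1,\dots,y_{q-1}\in H^0(\cO(1))$. Let $V$ be a smooth divisor cut out by an invariant section of $\cO(q)$. Then $p_*\cO_V=\cO_S$, and adjunction gives an equivariant isomorphism $\omega_V\cong p^*(\omega_S\otimes\Lambda)|_V$. Hence $X\to S/G$ has connected fibers, the general fiber $V_s$ of $V\to S$ has trivial canonical bundle, and
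\begin{equation}\label{eq:ring}
H^0(X,mK_X)=H^0\big(S,(\omega_S\otimes\Lambda)^{m}\big)^G.
\end{equation}

\subsection{Proof of Theorem \ref{thm:sharp}(1)}
Let $S$ be an elliptic curve and $\Lambda$ a line bundle of degree $b$ on $S$. The theta group of $\Lambda$ is a central extension of $S[b]$ by $\C^*$ with non-degenerate commutator pairing \cite[\S23]{mum}. Lift a basis of $S[b]$ to two elements of order $b$, and let $G$ be the group they generate. It is an extension of $S[b]$ by the group $\boldsymbol\mu_b$ of $b$-th roots of unity, which acts on $\Lambda$ by scalars. So $\Lambda^b$ descends to a line bundle $L$ of degree one on $E=S/S[b]$.

Take a non-zero $h\in H^0(E,L)$ and a general $g\in H^0(E,L^2)$, and pull them back to $S$. Since $L^2$ is free and $S\to E$ is \'etale, both $g$ and $g-h^2/4$ have simple zeros. Also $h^2/g$ is not constant. Put $q=2b$, and define $V$ by
\[
g\,x^{2b}+h\,x^by_1^b+y_1^{2b}+y_2^{2b}+\dots+y_{2b-1}^{2b}=0.
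\]
We check that $V$ is smooth. At a singular point we would have $y_i=0$ for $i\geq2$, hence $x\neq0$, and we may set $x=1$. The derivative in $y_1$ then gives $y_1=0$ or $y_1^b=-h/2$. In the first case $g$ would have a multiple zero, and in the second $g-h^2/4$ would.

Let $X_1=(V\times Z)/G$. A general fiber of $X_1\to E$ is $(V_s\times Z)/\boldsymbol\mu_b$. The group $\boldsymbol\mu_b$ acts on the top forms of $V_s\times Z$ through the faithful character $\Lambda_s$. So the canonical bundle of this fiber is torsion of order exactly $b$.

Put $X=X_1^d$, and let $f:X\to E^d$ be the product map. Its general fiber $F$ again has canonical bundle of order $b$. By \eqref{eq:ring} and the K\"unneth formula,
\[
H^0(X,jbK_X)=H^0(E^d,L^j\boxtimes\dots\boxtimes L^j)\qquad(j\geq1),
\]
and the other plurigenera vanish. The system on the right is non-empty for all $j\geq1$, and is birational exactly when $j\geq3$. Thus $f$ is the Iitaka fibration, its index is $b$, and $m(X)=3b$. Conditions (i) and (iii) hold.

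It remains to check that the variation is maximal. For general $s$, the variety $V_s$ is isomorphic to the hypersurface
\[
W_t:\quad x^{2b}+t\,x^by_1^b+y_1^{2b}+\dots+y_{2b-1}^{2b}=0,\qquad t^2=(h^2/g)(s).
\]
This hypersurface is smooth for $t\neq\pm2$. Since $b\geq2$, the monomial $x^by_1^b$ is not in the Jacobian ideal of $W_0$. By Griffiths' description of the infinitesimal period map \cite[Chapter 6]{voi}, the line spanned by the top form of $W_t$ is not flat. So some quotient of two of its periods is a non-constant meromorphic function on the universal cover of $\C\setminus\{\pm2\}$.

Let $\Pi(F)\subset\C$ be the countable set of quotients of periods, over rational homology classes, of the top form on the canonical cover of $F$. A generically finite surjective morphism of smooth projective varieties is surjective on rational homology, so pulling a form back does not change its set of periods. Hence $\Pi(F)$ is a birational invariant of $F$, and it can be computed on the \'etale cover $\prod_{i=1}^d(V_{s_i}\times Z)$. By the K\"unneth formula it contains the quotients of periods of each $V_{s_i}$.

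A given birational class of $F$ therefore leaves only countably many possibilities for each $s_i$. So, over a dense open subset of $E^d$, each birational class contains at most countably many fibers of $f$. This proves (ii).\qed

\subsection{Proof of Theorem \ref{thm:sharp}(2)}
Let $S=\PP^d$, with coordinates $u_0,\dots,u_d$. Let $G=\boldsymbol\mu_q^d$ act by scaling $u_1,\dots,u_d$, and let $\Lambda=\cO(d+2)$. Define $V$ by
\[
\big(u_0^{(d+2)q}+\dots+u_d^{(d+2)q}\big)x^q+y_1^q+\dots+y_{q-1}^q=0.
\]
It is smooth, because the coefficient of $x^q$ defines a smooth hypersurface of $S$. There is an equivariant isomorphism $(\omega_S\otimes\Lambda)^q\cong\cO(q)$. So for $X=(V\times Z)/G$, formula \eqref{eq:ring} gives
\[
\bigoplus_{j\geq0}H^0(X,jqK_X)=\C[u_0^q,\dots,u_d^q].
\]
Thus $|qK_X|$ defines the Iitaka fibration $X\to S/G=\PP^d$, and $H=\frac1q\cO(1)$. It follows that $a=(d+1)q$. The general fiber $V_s\times Z$ has trivial canonical bundle, so $b=1$. Finally $m(X)=q$, by Theorem \ref{thm:main}(1).\qed

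\begin{rmk}\label{rmk:curve}
The three bounds of Proposition \ref{prop:curve} are sharp.

For (3), take a curve of genus two and $m=2$.

For (2) with $b\geq2$, use Theorem \ref{thm:sharp}(1). For (2) with $b=1$, map the free group $\pi_1(E\setminus\{P\})$ of a punctured elliptic curve onto the dihedral group of order $8$. The commutator of two generators of that group has order two. So we get a Galois cover $V\to E$ branched only over $P$, with ramification index two. By \eqref{eq:inv}, $H^0(X,mK_X)=H^0(E,\rd{m/2}P)$, and $m=5$ fails.

For (1), let $V$ be the Klein quartic with its group of order $168$. Then \eqref{eq:inv} gives $H^0(X,mK_X)=H^0(\PP^1,\rd{mD})$, where
\[
D=K_{\PP^1}+\tfrac12P_1+\tfrac23P_2+\tfrac67P_3.
\]
Here $b=1$ and $a=84$, while $\deg\rd{85D}=0$. So $m=a+1$ fails.
\end{rmk}

\begin{thebibliography}{BCHM}

\bibitem[Am]{amb} F.~Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. \textbf{67} (2004), 229--255.

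\bibitem[Bi]{bir} C.~Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES \textbf{137} (2023), 47--105.

\bibitem[BCHM]{bchm} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BZ]{bz} C.~Birkar, D.-Q.~Zhang, \emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs}, Publ. Math. IH\'ES \textbf{123} (2016), 283--331.

\bibitem[BDPP]{bdpp} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem[DC1]{dc1} G.~Di Cerbo, \emph{Uniform bounds for the Iitaka fibration}, arXiv:1111.6662.

\bibitem[DC2]{dc2} G.~Di Cerbo, \emph{On Fujita's log spectrum conjecture}, arXiv:1210.5324.

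\bibitem[ETW]{etw} L.~Esser, B.~Totaro, C.~Wang, \emph{Varieties of general type with doubly exponential asymptotics}, Trans. Amer. Math. Soc. Ser. B \textbf{10} (2023), 288--309.

\bibitem[FG]{fg} O.~Fujino, Y.~Gongyo, \emph{On the moduli b-divisors of lc-trivial fibrations}, Ann. Inst. Fourier \textbf{64} (2014), 1721--1735.

\bibitem[FM]{fm} O.~Fujino, S.~Mori, \emph{A canonical bundle formula}, J. Differential Geom. \textbf{56} (2000), 167--188.

\bibitem[HM]{hm} C.~Hacon, J.~McKernan, \emph{Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. \textbf{166} (2006), 1--25.

\bibitem[HMX]{hmx} C.~Hacon, J.~McKernan, C.~Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. \textbf{177} (2013), 1077--1111.

\bibitem[HLS]{hls} Z.~Hu, K.~Liu, Y.~Shen, \emph{Uniform indices and effective Iitaka fibrations}, arXiv:2612.25064.

\bibitem[Ko]{kol} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

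\bibitem[La]{laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[Mu]{mum} D.~Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem[O1]{oai} OpenAI, \emph{Uniform pluricanonical Iitaka fibrations}, preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem[O2]{oai2} OpenAI, \emph{Uniform log Iitaka fibrations and bounded moduli denominators}, preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem[Pa]{pac} G.~Pacienza, \emph{On the uniformity of the Iitaka fibration}, Math. Res. Lett. \textbf{16} (2009), 663--681; arXiv:0709.0310.

\bibitem[Ta]{taka} S.~Takayama, \emph{Pluricanonical systems on algebraic varieties of general type}, Invent. Math. \textbf{165} (2006), 551--587.

\bibitem[Ts]{tsu} H.~Tsuji, \emph{Pluricanonical systems of projective varieties of general type I, II}, Osaka J. Math. \textbf{43} (2006) and \textbf{44} (2007).

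\bibitem[Vi]{vie} E.~Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. \textbf{1} (1983), 329--353.

\bibitem[VZ]{vz} E.~Viehweg, D.-Q.~Zhang, \emph{Effective Iitaka fibrations}, J. Algebraic Geom. \textbf{18} (2009), 711--730.

\bibitem[Vo]{voi} C.~Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
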